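\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage[ruled,linesnumbered]{algorithm2e}
\DontPrintSemicolon
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Atot}{\mathcal{A}_{\mathrm{tot}}}
\newcommand{\Stot}{\mathcal{S}_{\mathrm{tot}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bX}{\bar{\mathbf{X}}}
\newcommand{\bPhi}{\mathbf{\Phi}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\otilde}{\tilde{O}}

\title{Exact Optimization of Discounted Markov Decision Processes\\ in Subcubic Time}
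\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a $\gamma$-discounted Markov decision process with $\Atot$ state-action pairs can be solved exactly in $\otilde(\Atot^{2.407}\log\frac{2}{1-\gamma})$ expected arithmetic operations, and deterministically with exponent $2.529$. With constantly many actions per state, the best previous exponent was $3.372$, and evaluating a single policy has exponent $2.372$. Our algorithm is an interior point method that passes through all scales of the rewards with a nearly linear total number of coordinate updates. It also solves any linear program with $n$ variables, $d$ equations and circuit imbalance $\kappa$ in $\otilde(dn^{2.407}\log(n\kappa))$ expected operations, improving the bound of Dadush, Natura and V\'egh by nearly a factor of $n$.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}\label{sec:intro}

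A Markov decision process describes an agent that repeatedly picks an action, collects a reward and moves to a random state. Finding an optimal policy of a $\gamma$-discounted Markov decision process ($\gamma$-DMDP) from its full description is a basic task in operations research and reinforcement learning. It is also among the most studied families of linear programs \cite{Put94}. We write $\Stot$ for the number of states and $\Atot$ for the number of state-action pairs.

Solving a $\gamma$-DMDP \emph{approximately} now costs about as much as linear algebra. Evaluating one policy takes $O(\Stot^\omega)$ time, where $\omega\approx 2.372$ is the matrix multiplication bound of \cite{ADW25}. Interior point methods (IPMs) approximate the optimal values in $\otilde(\Atot^\omega)$ or $\otilde(\Stot\Atot+\Stot^{2.5})$ time, multiplied by a logarithm of the accuracy and the horizon \cite{CLS19,Bra20,BLL21}.

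Solving it \emph{exactly} has been far more expensive. The amounts by which actions fall short of optimal can lie at many unrelated scales, so no accuracy fixed in advance identifies an optimal policy. Ye \cite{Ye05} gave the first algorithm whose operation count depends only on the dimensions and $\log\frac1{1-\gamma}$. Policy iteration is also strongly polynomial for fixed $\gamma$ \cite{Ye11,HMZ13,Sch13}. Recently, Graur, Sidford and Tu \cite{GST26} reduced exact solving to $O(\Atot)$ approximate solves and policy evaluations, and to $\otilde(\Stot)$ of them with randomization. This gives the fastest known exact algorithms (see Table~\ref{tab:times}).

In these algorithms exactness costs a factor of at least $\Stot$, because every scale is paid for with a fresh solve of the whole problem. The goal of this paper is to remove this factor.

\subsection{Our Results}\label{sec:results}

Our main result removes nearly all of this factor when the number of actions per state is moderate. Running times count arithmetic operations and comparisons on real numbers, and $\otilde(f)$ hides factors polylogarithmic in $f$. Let $\Lambda=\log\frac{2}{1-\gamma}$.

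\begin{theorem}[Exact $\gamma$-DMDPs]\label{thm:mdp}
The optimal values and an optimal policy of a $\gamma$-DMDP can be computed in $\otilde(\Atot^{2.407}\Lambda)$ expected time, and deterministically in $\otilde(\Atot^{2.529}\Lambda)$ time.
\end{theorem}

When $\Atot=O(\Stot)$, the overhead of exact optimization over one policy evaluation thus falls from $\Stot$ to $\otilde(\Stot^{0.036})$, apart from the factor $\Lambda$. The randomized bound improves on the earlier ones whenever $\Atot\le\Stot^{1.4}$. The deterministic bound improves on the earlier deterministic bounds with logarithmic dependence on the horizon for all $\Stot$ and $\Atot$.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline
Paper & Running time & Type & Exponent if $\Atot=O(\Stot)$\\\hline
\cite{Ye05} & $O(\Atot^4\log\frac{\Stot}{1-\gamma})$ & Deterministic & $4$\\\hline
\cite{Sch13} & $O(\frac{\Stot^\omega\Atot+\Stot\Atot^2}{1-\gamma}\Lambda)$ & Deterministic & $3.372$\\\hline
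\cite{GST26} & $\otilde(\Atot^{\omega+1}\Lambda)$ & Deterministic & $3.372$\\\hline
\cite{GST26} & $\otilde(\Stot\Atot^{\omega}\Lambda)$ & Randomized & $3.372$\\\hline
\cite{GST26} & $\otilde((\Stot^2\Atot+\Stot^{3.5})\Lambda)$ & Randomized & $3.5$\\\hline
Theorem~\ref{thm:mdp} & $\otilde(\Atot^{2.529}\Lambda)$ & Deterministic & $2.529$\\\hline
Theorem~\ref{thm:mdp} & $\otilde(\Atot^{2.407}\Lambda)$ & Randomized & $2.407$\\\hline
\end{tabular}
\caption{Running times for exact solution of $\gamma$-DMDPs. The two other bounds of \cite{GST26} are polynomial in $\frac1{1-\gamma}$ and are also at least $\Stot^{\omega+1}$.}
\label{tab:times}
\end{table}

\paragraph{Stable Linear Programs.}
Theorem~\ref{thm:mdp} follows from a result about linear programs. Let $\bA\in\R^{n\times d}$ have rank $d$ and rows $a_1^\top,\dots,a_n^\top$, and consider
\[
\text{(P)}\quad\min\{c^\top x:\bA^\top x=b,\ x\ge0\},
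\qquad\qquad
\text{(D)}\quad\max\{b^\top y:\bA y\le c\}.
\]
A \emph{basis} is a set $B$ of $d$ rows with $\bA_B$ invertible. Its \emph{tableau} is $\bA\bA_B^{-1}$, its \emph{basic solution} is $\bA_B^{-\top}b$, and its \emph{reduced costs} are $c-\bA\bA_B^{-1}c_B$. It is \emph{optimal} if the last two vectors are nonnegative.

\begin{definition}[Stability]\label{def:stable}
For $K\ge2$, the program (P) is \emph{$K$-stable} if it has an optimal basis whose basic solution has all entries in $[1/K,K]$ and whose tableau has all entries in $[-K,K]$.
\end{definition}

The definition concerns a single unknown basis. It places no bound on $c$ or on how small the nonzero reduced costs may be.

\begin{theorem}[Stable Programs]\label{thm:stable}
Given $K$ and a $K$-stable program, optimal solutions of (P) and (D) can be computed deterministically in $\otilde(n^{2.529}\log K)$ time. A randomized algorithm computes them in $\otilde(n^{2.407}\log K)$ time with probability at least $3/4$, and otherwise reports failure. It never returns a wrong answer, even if the input is not $K$-stable.
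\end{theorem}

\paragraph{General Linear Programs.}
The \emph{circuit imbalance} of $\bA$ is the largest absolute value of an entry in any of its tableaux \cite{ENV22}. Building on Tardos \cite{Tar86}, Dadush, Natura and V\'egh \cite{DNV20} solve programs of circuit imbalance $\kappa$ exactly with $O(dn)$ approximate solves, in $O(dn^{\omega+1+o(1)}\log(n\kappa))$ time. We improve this by nearly a factor of $n$, using randomization.

\begin{theorem}[General Programs]\label{thm:lp}
Suppose that (P) has an optimal solution and that an upper bound $\kappa$ on the circuit imbalance of $\bA$ is given. For arbitrary real $b$ and $c$, optimal solutions of (P) and (D) can be computed in $\otilde(dn^{2.407}\log(n\kappa))$ expected time.
\end{theorem}

\paragraph{One Path for All Scales.}
We run a single IPM from start to finish. The barrier $-\sum_i\ln x_i$ is replaced by its second-order expansion around a vector of \emph{anchors}, which are refreshed lazily. Each step minimizes the objective over a slightly larger sublevel set of this quadratic model. A variable that becomes tiny is frozen, which corresponds to discarding an action. The running time rests on three observations.

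First, each step raises the barrier by a fixed amount, and freezing keeps the barrier below $O(n\log(nK))$. So there are $\otilde(n\log K)$ steps, whatever the objective is. One step may cross an arbitrarily wide range of scales.

Second, the objective never increases. Convexity then bounds the squared relative movement during $k$ steps by $O(k)$ (Lemma~\ref{lem:interval}), whereas the triangle inequality gives $O(k^2)$. As a result, $O(\log n)$ anchor changes per step suffice.

Third, the same bound lets us find the stale anchors with sketches. On average, a step then changes polylogarithmically many entries of a matrix and reads polylogarithmically many entries of its inverse.

\paragraph{Limitations.}
We do not reach the exponent $\omega$. The remaining gap comes from the dynamic inverse data structure of \cite{BNS19}. We do not improve on \cite{GST26} when $\Atot\ge\Stot^{1.46}$ and randomization is allowed. Our bounds keep the factor $\Lambda$, and we do not bound the bit length of intermediate numbers.

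\subsection{Additional Related Work}

\paragraph{Exact Algorithms for $\gamma$-DMDPs and Linear Programs.}
Discarding an action once its flux is small on the central path is the idea of \cite{Ye05}. Layered least squares IPMs \cite{VY96,DHNV20,ADL25} skip straight parts of the central path, and Monteiro and Tsuchiya \cite{MT08} bound its total curvature independently of $b$ and $c$. These works bound the number of iterations, each of which solves new linear systems. Our analysis also bounds the total number of changes to these systems. Kitahara and Mizuno \cite{KM13} analyze the simplex method under a condition on the sizes of basic solutions, with a bound linear in the ratio of these sizes.

A strongly polynomial algorithm for general linear programming was recently announced by OpenAI, and Li, Tang and Fang \cite{LTF26} reduce its exponent to $50$. Such algorithms have no dependence on $\gamma$ or $\kappa$. Our concern is the exponent when $\Lambda$ or $\log\kappa$ is moderate.

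\paragraph{Lazy Updates in IPMs.}
Updating only the coordinates that have changed goes back to Karmarkar \cite{Kar84} and underlies \cite{CLS19,Bra20}. We borrow the examination of changes over dyadic time intervals from that line of work (see \cite{DLY21}), and the detection of changes by sketching from \cite{BLSS20}. Those analyses allow $\Theta(k^2)$ coordinates to change in $k$ steps, which is too many over $n$ steps. The sublevel-set step and the linear bound that it gives are the main new ingredients here. For the linear algebra we use dynamic matrix inverse \cite{San04,BNS19,Bra21}.

\paragraph{Random Perturbations.}
The outer loop for Theorem~\ref{thm:lp} follows \cite{Tar86,DNV20}. We make each subproblem stable with an isolation argument in the style of \cite{MVV87,ST03,GSW12}.

\subsection{Paper Organization}

Section~\ref{sec:prelim} collects notation and tools. Section~\ref{sec:framework} presents the IPM and bounds its number of steps. Section~\ref{sec:implement} implements the steps and proves Theorems~\ref{thm:stable} and~\ref{thm:mdp}. Section~\ref{sec:general} proves Theorem~\ref{thm:lp}. Appendix~\ref{app:center} supplies the starting point of the IPM.

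\section{Preliminaries}\label{sec:prelim}

\paragraph{General Notation.}
Vector inequalities are entrywise, and $\one$ is the all-ones vector. For $I\subseteq[n]$, we write $\bA_I$ and $x_I$ for the corresponding rows and entries. Linear systems and row bases in dimension at most $n$ can be computed in $O(n^\omega)$ time.

\paragraph{$\gamma$-DMDPs.}
Each state $s$ has a nonempty set of actions. Action $a$ at $s$ has a reward $r_{s,a}\in\R$ and a distribution $p(s,a)$ over next states. A policy $\pi$ picks one action per state. With transition matrix $\mathbf P_\pi$ and rewards $r_\pi$, its values are $v_\pi=(\mathbf I-\gamma\mathbf P_\pi)^{-1}r_\pi$. The \emph{advantage} of $(s,a)$ at $v$ is $r_{s,a}+\gamma\langle p(s,a),v\rangle-v_s$. Some policy attains the optimal values $v_*$ at all states. All advantages at $v_*$ are nonpositive, and a policy is optimal exactly when its actions have advantage zero at $v_*$ \cite{Put94}.

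The \emph{flux program} is (P) with $n=\Atot$, $d=\Stot$, $b=\one$, $c=-r$, and the row $e_s-\gamma p(s,a)$ for each pair $(s,a)$.

\begin{lemma}\label{lem:mdp-stable}
The flux program is $\frac{2\Stot}{1-\gamma}$-stable, and $-v_*$ is its only optimal dual solution.
\end{lemma}

\begin{proof}
Let $B$ be the actions of an optimal policy $\pi$, so that $\bA_B=\mathbf I-\gamma\mathbf P_\pi$. The basic solution $\sum_{k\ge0}\gamma^k(\mathbf P_\pi^\top)^k\one$ has entries at least $1$ that sum to $\Stot/(1-\gamma)$. The rows of $\bA$ have $\ell_1$ norm at most $2$, and the entries of $\bA_B^{-1}$ lie in $[0,\frac1{1-\gamma}]$. Hence the tableau entries are at most $\frac2{1-\gamma}$ in absolute value. We have $\bA_B^{-1}c_B=-v_*$, so the reduced costs are the negated advantages at $v_*$ and $B$ is optimal. As the basic solution is positive, every optimal $y$ satisfies $\bA_By=c_B$.
\end{proof}

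\paragraph{Centered Programs.}
We call (P) \emph{centered} if $\bA^\top\one=b$ and $\one$ is a column of $\bA$. In this case $\one$ is feasible and minimizes the barrier. The next lemma is a standard big-$M$ construction, proved in Appendix~\ref{app:center}.

\begin{lemma}\label{lem:center}
Solving a $K$-stable program with $n$ variables reduces in $O(n^2)$ time to solving a centered $3n^2K^2$-stable program with $n+2$ variables.
\end{lemma}

\paragraph{Data Structures.}
Van den Brand \cite{Bra21} showed that the value of a matrix formula is a block of the inverse of a matrix assembled from its inputs. Together with the dynamic inverse algorithms of \cite{San04,BNS19}, this gives the following.

\begin{fact}[\cite{BNS19,Bra21}]\label{fact:dynamic}
Let $f$ be a constant-size formula built from matrix addition, subtraction, multiplication and inversion, whose inputs have at most $N$ rows and columns. There are deterministic data structures with $O(N^\omega)$ preprocessing that support changing one entry of one occurrence of an input, provided that all inverses in $f$ continue to exist, and that
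\begin{enumerate}
\item[(a)] return any column of $f$, in $O(N^{1.529})$ time per change or query, or
\item[(b)] return any entry of $f$, in $O(N^{1.407})$ time per change or query.
\end{enumerate}
\end{fact}

\begin{fact}[CountSketch \cite{CCF04}]\label{fact:sketch}
For $\ell\ge1$ and $\xi\in(0,1/2)$ there is a random matrix $\bPhi$ with $O(\ell\log(n/\xi))$ rows and $n$ columns such that the following holds for each fixed $w\in\R^n$. From $\bPhi w$ one can compute, in $O(n\log(n/\xi))$ time, a vector $\hat w$ that satisfies $\|\hat w-w\|_\infty\le\|w\|_2/\sqrt\ell$ with probability at least $1-\xi$.
\end{fact}

\section{From Quadratic Models to Exact Solutions}\label{sec:framework}

In this section we present our IPM (Algorithm~\ref{alg:main}) and prove that it solves a centered $K$-stable program in $\otilde(n\log K)$ steps. We assume $n\ge2$ and set
\[
J=\lceil\log_2n\rceil,\qquad
\eps=\frac1{8000J^4},\qquad
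\theta=5J\eps,\qquad
\lambda=\frac{\eps^2}{16},\qquad
\tau=\frac1{4n^3K^2}.
\]
These choices give $\theta\le1/2$ and $J\theta^3=\lambda/4$.

The algorithm keeps a feasible point $x$, anchors $\bar x>0$, and a set $L$ of \emph{live} coordinates. The other coordinates are \emph{frozen} at their anchors. The anchors and $L$ define a model of the barrier and an affine space:
\[
\psi(z)=\sum_{i=1}^n\psi_i(z_i),\qquad
\psi_i(z_i)=-\ln\bar x_i-\Big(\frac{z_i}{\bar x_i}-1\Big)+\frac12\Big(\frac{z_i}{\bar x_i}-1\Big)^2,
\]
\[
\cH=\{z\in\R^n:\bA^\top z=b,\ z_i=\bar x_i\text{ for all }i\notin L\}.
\]
We write $\delta_i=x_i/\bar x_i-1$ for the relative deviation of $x$ from the anchors. If $x_i\neq 0$, then $\psi_i'(x_i)=-(1-\delta_i)/\bar x_i=-(1-\delta_i^2)/x_i$. The model is accurate near the anchors, because
\begin{equation}\label{eq:taylor}
\big|\ln(1+\alpha)-\alpha+\alpha^2/2\big|\le|\alpha|^3\qquad\text{for }|\alpha|\le1/2 .
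\end{equation}

For $t\ge0$, let $z(t)$ be the minimizer of $t\,c^\top z+\psi(z)$ over $\cH$. Unless $c^\top z$ is constant on $\cH$, the value $\psi(z(t))$ grows continuously from $\min_{\cH}\psi$ to infinity. A step moves to a point $z(t)$ whose model value is slightly above the current one. Such a point exists because $x\in\cH$.

A superscript $q$ denotes the state at the end of step $q$, and superscript $0$ denotes the initial state. To \emph{reset} coordinate $i$ is to set $\bar x_i\gets x_i$. Coordinates wait for their resets in queues $Q_1,\dots,Q_J$. When $2^j$ divides $q$, let $w=\delta^q-\delta^{q-2^j}$, and let $U$ be the set of coordinates that were not reset in steps $q-2^j+1,\dots,q$. We call a set $Q$ \emph{valid for level $j$} if
\[
\{i\in U:|w_i|\ge\eps\}\ \subseteq\ Q\ \subseteq\ \{i\in U:|w_i|\ge\eps/2\}.
\]

\begin{algorithm}[t]
\caption{Solving a Centered $K$-Stable Program}\label{alg:main}
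$x\gets\one$, $\bar x\gets\one$, $L\gets[n]$, $Q_J\gets[n]$, and $Q_j\gets\emptyset$ for $1\le j<J$.\;
\For{$q=1,2,\dots$}{
  \For{$j=1,\dots,J$ with $Q_j\ne\emptyset$}{
    Remove any coordinate $i$ from $Q_j$.\;
    \If{$i\in L$}{
      $\bar x_i\gets x_i$.\tcp*{reset $i$}
      \lIf(\tcp*[f]{freeze $i$}){$x_i<\tau$}{$L\gets L\setminus\{i\}$}
    }
  }
  \If{$c^\top z$ is constant on $\cH$}{
    Let $F=[n]\setminus L$, and solve $\bA_Ly=c_L$.\;
    Let $f\in\R^L$ minimize $\sum_{i\in L}f_i^2/x_i^2$ subject to $\bA_L^\top f=\bA_F^\top x_F$.\;
    \Return the vector equal to $x_L+f$ on $L$ and to $0$ on $F$, together with $y$.\;
  }
  Choose $t>0$ with $\lambda/2\le\psi(z(t))-\psi(x)\le\lambda$, and set $x\gets z(t)$.\label{line:step}\;
  \lFor{$1\le j<J$ with $2^j\mid q$}{$Q_j\gets$ any set valid for level $j$}
  \lIf{$2^J\mid q$}{$Q_J\gets L$}
}
\end{algorithm}

The analysis has four parts. Section~\ref{sec:move} bounds the movement of the iterate as long as it stays close to the anchors. Section~\ref{sec:accurate} shows that the queues keep it close. Section~\ref{sec:freeze} shows that freezing is safe, and Section~\ref{sec:together} combines these facts.

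\subsection{Bounding the Movement}\label{sec:move}

Call time $q$ \emph{accurate} if $\|\delta^p\|_\infty\le\theta$ for all $p\le q$. In particular, $x^p>0$ at all these times. The following lemma is the key estimate of the paper.

\begin{lemma}[Linear Growth]\label{lem:interval}
Let time $q$ be accurate, let $p<q$, and let $Z$ be the set of coordinates reset in steps $p+1,\dots,q$. Then
\[
\sum_{i\notin Z}(\delta_i^q-\delta_i^p)^2\le\frac72\lambda\,(q-p).
\]
\end{lemma}

Its proof uses two helper lemmas. The first is the only place where the objective enters the movement analysis.

\begin{lemma}\label{lem:optimality}
If $z\in\cH^p$ and $c^\top z\le c^\top x^p$, then $\langle\nabla\psi^p(x^p),z-x^p\rangle\ge0$. In particular, this holds for $z=x^q$ whenever $q\ge p$.
\end{lemma}

\begin{proof}
For $p\ge1$, the point $x^p$ minimizes $t\,c^\top z+\psi^p(z)$ over $\cH^p$ for some $t>0$. The inner product therefore equals $t\,c^\top(x^p-z)\ge0$. For $p=0$ the gradient is $-\one$, and the inner product is zero because the program is centered.

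A coordinate is frozen at its current value, so $x^{q-1}\in\cH^q\subseteq\cH^{q-1}$. With the value $t$ chosen in step $q$, we get
\[
t\,c^\top x^q+\psi^q(x^q)\le t\,c^\top x^{q-1}+\psi^q(x^{q-1}).
\]
Since $\psi^q(x^q)>\psi^q(x^{q-1})$, it follows that $c^\top x^q<c^\top x^{q-1}$. This proves the second claim.
\end{proof}

The second helper lemma controls a single step. Let $\Psi^q=\psi^q(x^q)$, so that $\Psi^0=0$.

\begin{lemma}\label{lem:step}
Suppose that time $q-1$ is accurate and that step $q$ reaches Line~\ref{line:step}. Let $h_i=(x_i^q-x_i^{q-1})/\bar x_i^q$. Then
\[
\|h\|_2\le\eps\qquad\text{and}\qquad\lambda/4\le\Psi^q-\Psi^{q-1}\le5\lambda/4 .
\]
Moreover, $\delta_i^q=h_i$ if $i$ is reset in step $q$, and $\delta_i^q=\delta_i^{q-1}+h_i$ otherwise.
\end{lemma}

\begin{proof}
The last claim is immediate from the definitions. Write $x=x^{q-1}$, and let $Z$ be the set of at most $J$ coordinates reset in step $q$. Resetting $i$ changes $\psi_i(x_i)$ to $-\ln x_i$. By \eqref{eq:taylor}, this is a change of at most $\theta^3$. Hence $|\psi^q(x)-\psi^{q-1}(x)|\le J\theta^3=\lambda/4$, and Line~\ref{line:step} gives the bounds on $\Psi^q-\Psi^{q-1}$.

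Resetting $i$ changes $\psi_i'(x_i)$ by $-(\delta_i^{q-1})^2/x_i$. Since $\psi^q$ is quadratic, Lemma~\ref{lem:optimality} gives
\begin{align*}
\lambda\ge\psi^q(x^q)-\psi^q(x)
&=\langle\nabla\psi^{q-1}(x),x^q-x\rangle-\sum_{i\in Z}(\delta_i^{q-1})^2h_i+\frac12\|h\|_2^2\\
&\ge-\theta^2\sqrt J\,\|h\|_2+\frac12\|h\|_2^2
\ \ge\ \frac14\|h\|_2^2-J\theta^4 .
\end{align*}
Thus $\|h\|_2^2\le4\lambda+4J\theta^4\le5\lambda\le\eps^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:interval}]
For each coordinate, define
\[
E_i=\psi_i^q(x_i^q)-\psi_i^p(x_i^p)-(\psi_i^p)'(x_i^p)\,(x_i^q-x_i^p).
\]
By Lemmas~\ref{lem:optimality} and~\ref{lem:step},
\begin{equation}\label{eq:sumE}
\sum_iE_i\le\Psi^q-\Psi^p\le\frac54\lambda(q-p).
\end{equation}
If $i\notin Z$, then $\psi_i^q$ and $\psi_i^p$ are the same quadratic, and $E_i=\frac12(\delta_i^q-\delta_i^p)^2$.

Now let $i\in Z$. Put $\alpha=\delta_i^p$ and $g=-(\psi_i^p)'(x_i^p)=(1-\alpha)/\bar x_i^p>0$. By \eqref{eq:taylor}, $\psi_i^q(x_i^q)\ge-\ln x_i^q-\theta^3$. Also $gz-\ln z\ge1+\ln g$ for every $z>0$, and $gx_i^p=1-\alpha^2$. Therefore
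\begin{align*}
E_i&\ge-\theta^3+\big(1+\ln(1-\alpha)-\ln\bar x_i^p\big)-(1-\alpha^2)-\Big(-\ln\bar x_i^p-\alpha+\frac{\alpha^2}2\Big)\\
&=-\theta^3+\ln(1-\alpha)+\alpha+\frac{\alpha^2}2\ \ge\ -2\theta^3 .
\end{align*}
This bound holds however far coordinate $i$ has moved. Since $|Z|\le J(q-p)$, we get $\sum_{i\in Z}E_i\ge-\frac12\lambda(q-p)$. Combining this with \eqref{eq:sumE} proves the lemma.
\end{proof}

\subsection{Keeping the Anchors Accurate}\label{sec:accurate}

We next show that one reset per queue in each step is enough.

\begin{lemma}\label{lem:accurate}
Every time is accurate.
\end{lemma}

\begin{proof}
We use induction on $q$. We have $\delta^0=0$, so suppose that time $q-1$ is accurate.

Consider a queue $Q_j$ formed at a time $k\le q-1$. If $j<J$, then validity and Lemma~\ref{lem:interval} give
\[
|Q_j|\le\frac{(7/2)\lambda2^j}{(\eps/2)^2}<2^j .
\]
If $j=J$, then $|Q_j|\le n\le2^J$. In both cases every member is removed during steps $k+1,\dots,k+2^j$, and it is reset at that point if it is still live.

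Frozen coordinates have $\delta_i^q=0$. Fix a coordinate $i$ that is live at time $q$. Let $p\le q$ be the last step in which it was reset, or $p=0$ if there is none. By Lemma~\ref{lem:step}, $|\delta_i^p|\le\eps$. The queue $Q_J$ receives $i$ at the first multiple of $2^J$ that is at least $p$, so $q-p<2^{J+1}$.

A \emph{dyadic interval} has the form $[k,k+2^j]$ with $2^j\mid k$. Call it \emph{admissible} if it lies in $[p,q]$ and either $j=0$ or $k+2^{j+1}\le q$. Admissible intervals have $j<J$. We claim that $\delta_i$ changes by at most $\eps$ between the endpoints of an admissible interval. For $j=0$ this is Lemma~\ref{lem:step}. For $j\ge1$, a larger change would put $i$ in the queue $Q_j$ formed at time $k+2^j$. Then $i$ would be reset after step $p$ and no later than step $k+2^{j+1}\le q$, contradicting the choice of $p$.

The maximal admissible intervals partition $[p,q]$. Let $[k,k+2^j]$ be one of them. Its dyadic parent $[k',k'+2^{j+1}]$ is not admissible, so $k'<p$ or $k'+2^{j+2}>q$. In the first case the parent has $p$ in its interior, which leaves one possible $k$. In the second case $q-2^{j+2}<k\le q-2^j$, which leaves three. So there are at most $4J$ maximal intervals, and $|\delta_i^q|\le(4J+1)\eps\le\theta$.
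\end{proof}

\subsection{Freezing Variables}\label{sec:freeze}

Let $B$ be the basis promised by Definition~\ref{def:stable}. Let $x_B^*$ be its basic solution, $y^*=\bA_B^{-1}c_B$, and $s^*=c-\bA y^*\ge0$.

\begin{lemma}\label{lem:freeze}
At every time, $x_i\ge\frac1{3nK}$ for all $i\in B$. In particular, no coordinate of $B$ is ever frozen.
\end{lemma}

\begin{proof}
The bound holds initially. Suppose that it holds at time $q-1$. As $\frac1{3nK}>\tau$, we have $B\subseteq L^q$. From here on we omit the superscript $q$ and let $F=[n]\setminus L$.

Define $z$ by $z_F=x_F$, $z_{L\setminus B}=0$ and
\[
z_B=x_B^*-\bA_B^{-\top}\bA_F^\top x_F .
\]
Then $z\in\cH$. The entries of $x_F$ are below $\tau$ and the tableau entries are bounded by $K$. Hence each entry of $z_B$ is at least $1/K-nK\tau\ge1/(2K)$. Moreover,
\[
c^\top(x-z)=(s^*)^\top(x-z)=\sum_{i\in L\setminus B}s_i^*x_i\ge0 .
\]
So Lemma~\ref{lem:optimality} applies to $z$, and it gives
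\[
\sum_{i\in L}(1-\delta_i^2)\frac{z_i}{x_i}\le\sum_{i\in L}(1-\delta_i^2)\le n .
\]
All terms on the left are nonnegative, and $1-\delta_i^2\ge3/4$. Thus $x_i\ge\frac{3z_i}{4n}\ge\frac1{3nK}$ for $i\in B$.
\end{proof}

\subsection{Putting Everything Together}\label{sec:together}

\begin{theorem}[Correctness and Step Count]\label{thm:framework}
On a centered $K$-stable program, Algorithm~\ref{alg:main} stops after $O(n\log^8n\,\log(nK))$ steps and returns optimal solutions of (P) and (D). This holds for every permitted choice of queues and step sizes. The matrix $\bA_L$ has rank $d$ throughout.
\end{theorem}

\begin{proof}
The rank claim follows from Lemma~\ref{lem:freeze}. A live coordinate has anchor at least $\tau$. By Lemma~\ref{lem:accurate}, a frozen coordinate has anchor at least $(1-\theta)\tau\ge\tau/2$. Hence $\Psi^q\le n(1+\ln(2/\tau))$. Lemma~\ref{lem:step} gives $\Psi^q\ge q\lambda/4$, which bounds the number of steps.

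When the algorithm stops, $c^\top z$ is constant on $\cH$, so $\bA_Ly=c_L$ has a solution. Since $B\subseteq L$, this solution is $y^*$. Thus $y$ is dual feasible and $s_L^*=0$.

The equation $\bA_L^\top f=\bA_F^\top x_F$ has a solution supported on $B$ with entries at most $nK\tau$ in absolute value. By Lemma~\ref{lem:freeze}, the minimizing $f$ therefore satisfies
\[
\Big(\sum_{i\in L}f_i^2/x_i^2\Big)^{1/2}\le\sqrt n\cdot nK\tau\cdot3nK<1 .
\]
So $x_L+f\ge0$, and $\bA_L^\top(x_L+f)=b$. The returned primal point is feasible and complementary to $y$, and hence both are optimal.
\end{proof}

\section{Fast Implementation}\label{sec:implement}

In this section we implement the steps of Algorithm~\ref{alg:main} without storing $x$. We first express everything that a step needs through matrix formulas. We then give the deterministic and randomized implementations.

\paragraph{Formulas for a Step.}
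Let $\bX=\operatorname{diag}(\bar x)$. For $i\in L$, let $\bD_{ii}=\bar x_i^2$ and $\hat x_i=2\bar x_i$. For $i\notin L$, let $\bD_{ii}=0$ and $\hat x_i=\bar x_i$. With $\bD$ diagonal, put
\[
\bN=(\bA^\top\bD\bA)^{-1},\qquad
\bG=\bD-\bD\bA\bN\bA^\top\bD,\qquad
\nu=c^\top\bG c .
\]
The inverse exists by Theorem~\ref{thm:framework}. For fixed anchors, $\psi$ differs by a constant from $\chi(z)=\frac12\sum_i(z_i/\bar x_i-2)^2$, so no logarithms are needed. The optimality conditions for $z(t)$ say that $z(t)=\hat x+\bD(\bA y-tc)$ for some $y$. Solving them gives
\begin{align}
z(0)&=\hat x+\bD\bA\bN(b-\bA^\top\hat x),
& z(t)&=z(0)-t\,\bG c,\label{eq:z}\\
\chi(z(0))&=\tfrac12(b-\bA^\top\hat x)^\top\bN(b-\bA^\top\hat x)+\tfrac12(n-|L|),
& \chi(z(t))&=\chi(z(0))+\tfrac12t^2\nu .\label{eq:chi}
\end{align}
Also $\nu=\|\bX^{-1}\bG c\|_2^2$, and $\nu=0$ exactly when $c^\top z$ is constant on $\cH$.

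We regard $\bD$, $\hat x$ and $\bX^{-1}$ as inputs, along with the fixed data. Then $z(0)$, $\bG c$, $\nu$ and the quadratic form in \eqref{eq:chi} are constant-size formulas. A reset changes one entry of each of these three inputs. Every inverse in the formulas contains a single occurrence of $\bD$, so it exists while the occurrences are updated one at a time. Hence Fact~\ref{fact:dynamic} applies.

At the start of a step, before changing any input, we read $x_i$ from \eqref{eq:z} for the at most $J$ coordinates to be reset. We keep the number $\chi(x)$ explicitly. A reset replaces one of its terms by $1/2$, and \eqref{eq:chi} gives its value after Line~\ref{line:step}. When the algorithm stops, we recompute $x$ from the previous anchors and $t$, and we form the output in $O(n^\omega)$ time.

\paragraph{Choosing the Step Size.}
Let $g=\chi(x)-\chi(z(0))$, which lies in $[0,2n]$. Line~\ref{line:step} asks for $t>0$ with
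\[
g+\lambda/2\le t^2\nu/2\le g+\lambda .
\]
Square roots are not needed if we know a number $\rho$ with
\begin{equation}\label{eq:rho}
\sqrt{\nu/n}\le\rho\le\sqrt{n\nu}.
\end{equation}
Indeed, the permitted values of $t$ then form a subinterval of $[0,3n/\rho]$ of relative length $\Omega(\lambda/n^2)$. Bisection finds one of them in $O(\log n)$ operations.

It remains to find $\rho$ and the valid sets.

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
By Lemma~\ref{lem:center}, we may assume that the program is centered. Let $T=\otilde(n\log K)$ be the step bound of Theorem~\ref{thm:framework}.

\emph{Deterministic algorithm.} We use Fact~\ref{fact:dynamic}(a) to read the columns $z(0)$ and $\bG c$ in every step. We take $\rho=\|\bX^{-1}\bG c\|_\infty$. We compute $\delta$ explicitly, and for each $j$ we store its value at the last multiple of $2^j$. The valid sets can then be read off. A step costs $\otilde(n^{1.529})$.

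\emph{Randomized algorithm.} Divide the steps into epochs of length $2^J$. At the start of an epoch we draw the following matrices independently.
\begin{itemize}
\item For each $1\le j<J$ and each dyadic interval $I$ of length $2^j$ in the epoch, a sketch $\bPhi_I$ from Fact~\ref{fact:sketch} with $\ell=1616J^32^j$ and $\xi=1/(8T)$.
\item For each step $q$ of the epoch, a matrix $\bPhi_q$ with $\lceil\log_2(8T)\rceil$ rows of uniformly random signs.
\end{itemize}
Stack these into one matrix $\bPhi$, which has $\otilde(n)$ rows, up to factors polylogarithmic in $T$. We build the data structure of Fact~\ref{fact:dynamic}(b) for the formulas above and for $\bPhi(\bX^{-1}z(0)-\one)$ and $\bPhi\bX^{-1}\bG c$. By \eqref{eq:z}, any entry of $\bPhi\delta$ can be read with two queries.

In step $q$ we take $\rho=\|\bPhi_q\bX^{-1}\bG c\|_\infty$. The upper bound in \eqref{eq:rho} always holds. For a fixed vector $v$ and a random sign vector $\sigma$, we have $|\sigma^\top v|\ge\|v\|_\infty$ with probability at least $1/2$. This follows by conditioning on all signs except the one at a largest entry. So the lower bound fails with probability at most $1/(8T)$.

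For an interval $I=[q-2^j,q]$, we read $\bPhi_I\delta$ at both endpoints. This gives $\bPhi_Iw$ for $w=\delta^q-\delta^{q-2^j}$. Suppose that no earlier sketch has failed, so that Section~\ref{sec:framework} applies up to time $q$. At most $J2^j$ coordinates were reset during $I$, and each has $|w_i|\le2\theta$. Lemma~\ref{lem:interval} bounds the other coordinates. Together,
\[
\|w\|_2^2\le\frac72\lambda2^j+4\theta^2J2^j\le101J^32^j\eps^2 .
\]
With probability at least $1-1/(8T)$, the estimate therefore satisfies $\|\hat w-w\|_\infty\le\eps/4$. In this case the coordinates that were not reset during $I$ and have $|\hat w_i|\ge3\eps/4$ form a valid set.

The data structure returns exact values, so a sketch has no influence on the iterates before its single use. It is therefore independent of the vector to which it is applied. At most $T$ sketches of each kind are used, so all of them succeed with probability at least $3/4$.

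For the cost, we suppress factors polylogarithmic in $T$. Level $j$ makes $O(2^j)$ queries every $2^j$ steps. A step thus makes $O(1)$ changes and queries on average, and spends $O(n)$ time on decoding. Each rebuild costs $O(n^\omega)$ and serves at least $n$ steps. The total time is $\otilde(Tn^{1.407})$.

Finally, we abort if this time bound is exceeded or a division by zero occurs. We check feasibility and complementarity of the output for the original program, and report failure if the check does not pass. So no wrong answer is returned on any input.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mdp}]
By Lemma~\ref{lem:mdp-stable}, Theorem~\ref{thm:stable} applies to the flux program with $\log K=O(\Lambda+\log\Stot)$. We repeat the randomized algorithm until it succeeds. The dual solution gives $v_*$. Choosing an action of advantage zero at each state gives an optimal policy.
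\end{proof}

\section{An Algorithm for General Linear Programs}\label{sec:general}

In this section we prove Theorem~\ref{thm:lp}. A small random change of $b$ makes the program stable. Solving the changed program reveals a constraint of (D) that is tight at every optimum, and we use that constraint to eliminate one dimension.

Assume that (P) has an optimal solution. If $b\ne0$, fix any basis $B_0$ and scale $b$ so that $\|\bA_{B_0}^{-\top}b\|_\infty=1$. This does not change the optimal set of (D). Let $\eta=1/(2n^2\kappa^2)$, and draw $u_1,\dots,u_n$ independently and uniformly from $\{\eta k/(4n):k=1,\dots,4n\}$. The \emph{perturbed program} has right-hand side $b+\bA^\top u$. It has an optimal solution for every $u\ge0$.

\begin{lemma}\label{lem:isolate}
With probability at least $3/4$, the perturbed program is $16n^3\kappa^2$-stable.
\end{lemma}

\begin{proof}
For the analysis only, replace $c$ by $c'=c+(\zeta,\zeta^2,\dots,\zeta^n)$ with $\zeta>0$ sufficiently small. Then every basis has nonzero reduced costs outside the basis, and nonnegative reduced costs for $c'$ imply the same for $c$. So for every $u\ge0$ the optimal primal solution $x$ is unique, and an optimal basis $B$ for $c'$ is optimal for $c$.

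Fix $i$ and all $u_j$ with $j\ne i$. Let $\beta_i\in[0,\infty]$ be the infimum of the values $u_i\ge0$ for which some optimal dual solution is tight at $i$. Let $\mu=\eta/(8n)$, which is half the grid spacing. The event $u_i\in[\beta_i,\beta_i+\mu]$ has probability at most $1/(4n)$. With probability at least $3/4$ it occurs for no $i$, and we assume this.

Let $i\in B$. Then $u_i\ge\beta_i$, and hence $u_i>\beta_i+\mu$. So for some value $u_i'\le u_i-\mu$ there is an optimal pair $(x',y')$ with $y'$ tight at $i$. The point $x'+(u_i-u_i')e_i$ is feasible for $u$ and complementary to $y'$. By uniqueness it equals $x$. Thus $x_i\ge\mu=1/(16n^3\kappa^2)$.

The tableau entries of $B$ are bounded by $\kappa$. The basic solution is
\[
(\bA_{B_0}\bA_B^{-1})^\top\bA_{B_0}^{-\top}b+(\bA\bA_B^{-1})^\top u,
\]
and its entries are at most $2n\kappa$.
\end{proof}

The next lemma is a form of the proximity argument of \cite{Tar86,DNV20}. We include its short proof.

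\begin{lemma}\label{lem:tight}
Let $b\ne0$, and let $(\tilde x,\tilde y)$ be optimal for the perturbed program. Among the nonzero rows of $\bA$, let $i$ maximize $\tilde x_i$. Then every optimal solution of (D) is tight at $i$.
\end{lemma}

\begin{proof}
We have $\bA_{B_0}^{-\top}b=(\bA\bA_{B_0}^{-1})^\top(\tilde x-u)$. So some nonzero row $j$ has $|\tilde x_j-u_j|\ge1/(n\kappa)$. Since $\tilde x\ge0$ and $0\le u_j\le\eta$, it follows that
\begin{equation}\label{eq:large}
\tilde x_i\ge\tilde x_j\ge\frac1{n\kappa}>\kappa\|u\|_1 .
\end{equation}
Let $\tilde s=c-\bA\tilde y$, so that $\tilde s_i=0$. Suppose that an optimal $y$ for (D) has slack $s=c-\bA y$ with $s_i>0$.

The vector $s-\tilde s$ lies in the column space of $\bA$. By conformal decomposition, this space contains a nonzero vector $g=\bA h$ of minimal support such that $g_i=1$ and each nonzero $g_j$ has the sign of $s_j-\tilde s_j$. By minimality, the rows where $g$ vanishes have rank $d-1$. Choosing $d-1$ independent ones and adding $i$ gives a basis whose tableau has $g$ as a column. Hence $\|g\|_\infty\le\kappa$.

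If $g_j>0$ then $s_j>0$, so $y+\zeta h$ is feasible for small $\zeta>0$. Optimality of $y$ gives $0\ge b^\top h=(\tilde x-u)^\top g$. If $g_j<0$ then $\tilde s_j>0$, so $\tilde x_j=0$. Therefore
\[
\tilde x_i\le\tilde x^\top g\le u^\top g\le\kappa\|u\|_1,
\]
which contradicts \eqref{eq:large}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
\emph{The dual solution.} We proceed in rounds. In each round we draw $u$ and run the randomized algorithm of Theorem~\ref{thm:stable} with $K=16n^3\kappa^2$, repeating both until it succeeds. By Lemma~\ref{lem:isolate}, this takes $O(1)$ attempts in expectation.

If $b=0$, then $\tilde y$ is optimal for (D), and we stop. Otherwise, we take $i$ from Lemma~\ref{lem:tight}, impose $a_i^\top y=c_i$, and use this equation to eliminate one coordinate of $y$. The optimal set of (D) is unchanged. The new program has the same form with $d-1$ columns. Its tableaux are submatrices of tableaux of $\bA$, so the bound $\kappa$ remains valid. If no columns remain, the single remaining point is optimal.

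There are at most $d$ rounds, each taking $\otilde(n^{2.407}\log(n\kappa))$ expected time. Let $I$ be the set of rows whose equations were imposed. These rows are linearly independent, and they are tight in every optimal solution of (D). At the end the objective is constant on the remaining affine space, so $b$ lies in their span.

\emph{The primal solution.} If $b=0$, we return $0$. Otherwise, delete the variables with positive slack at the dual optimum just found, and drop redundant equations. The bound $\kappa$ remains valid, and every feasible point of the new program is optimal for (P). Give its variables independent uniform costs from $\{1,\dots,2n\}$.

We claim that the new optimum is unique with probability at least $1/2$. Fix all costs except that of $i$. If some optimal solution has $x_i=0$, then at every larger cost of $i$ all optimal solutions have $x_i=0$. So there is at most one cost at which optimal solutions with $x_i=0$ and with $x_i>0$ both exist. With probability at least $1/2$, no variable has this cost. Then all optimal solutions have the same support, which forces the optimal face to be a single vertex $x^\circ$.

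Run the dual procedure on the new program to obtain its set $I$. Suppose that the optimum is unique. By strict complementarity, $I$ is contained in the support of $x^\circ$. The rows in this support are linearly independent, and $b$ is in the span of the rows in $I$. So $x^\circ$ is the unique solution of $\bA^\top x=b$ supported on $I$. We compute that solution and return it if it is nonnegative. Otherwise we draw new costs. The expected number of trials is at most two.
\end{proof}

\appendix
\section{From Stable Programs to Centered Programs}\label{app:center}

\begin{proof}[Proof of Lemma~\ref{lem:center}]
Let $B$ be the promised basis, with tableau $\bT$ and dual solution $y^*$. Divide $b$ by $K$, so that the basic solution $x_B^*$ has entries in $[1/K^2,1]$. We undo this scaling at the end. Put $M=1+2n^2K\|c\|_\infty$, and consider the program
\[
\min\ c^\top x+M\alpha\quad\text{s.t.}\quad
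\bA^\top x+\alpha(b-\bA^\top\one)=b,\qquad
\one^\top x+\alpha+\zeta=n+2,\qquad
x,\alpha,\zeta\ge0 .
\]
The all-ones point is feasible, and the last equation has all coefficients equal to one. So the program is centered.

The variables in $B$ together with $\zeta$ form a basis. Its basic solution is $(x_B^*,\,n+2-\one^\top x_B^*)$, with entries in $[1/K^2,n+2]$. Let
\[
h=\bA_B^{-\top}(b-\bA^\top\one)=x_B^*-\bT^\top\one ,
\]
so that $\|h\|_\infty\le2nK$. The tableau row of $x_i$ is $(\bT_i,\,1-\bT_i\one)$, and that of $\alpha$ is $(h^\top,\,1-h^\top\one)$. All their entries are at most $3n^2K$ in absolute value.

The dual solution of this basis is $(y^*,0)$. The reduced costs of $x$ are unchanged, and the reduced cost of $\alpha$ is $M-h^\top c_B\ge1$. Hence the basis is optimal and the program is $3n^2K^2$-stable.

The basic solution is positive, so $(y^*,0)$ is the only optimal dual solution. Every optimal primal solution has $\alpha=0$. Its $x$-part is then feasible for (P) and complementary to $y^*$.
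\end{proof}

\end{document}
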